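# Tight Bounds for k-Mismatch Text Indexing

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $k$-errata tree (2004) indexes a text of length $n$ in $O(n\log^k n)$ space. It reports all $occ$ occurrences with at most $k$ mismatches of a length-$m$ pattern in $O(m+\log^k n\log\log n+occ)$ time. At this query time, later work has lowered the space exponent by less than 2.

We determine the whole space–time trade-off for constant alphabets and every constant $k\ge3$, in a model that extends the pointer machine. For query time $O(m+\log^{\tau+o(1)}n+occ)$ we find the exact optimal exponent of $\log n$ in the space. It is $k-2\sqrt\tau+O(1)$ for $k-1\le\tau\le (k+2)^2/4$. For large alphabets we show, in the same model, that errata trees are optimal in both space and time up to powers of $\log\log n$.

On the word RAM, our constant-alphabet indexes improve the best known space and time simultaneously for every $k\ge2$. If only one occurrence is required, the space exponent at query time $O(m+\log^{k+o(1)}n)$ falls to about $2k/3$.

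## 1. Introduction

Let $T$ be a text of length $n$ and $P$ a pattern of length $m$. An *occurrence* of $P$ is a position $i$ such that $T[i..i+m)$ and $P$ have Hamming distance at most $k$. A *$k$-mismatch index* for $T$ reports all $occ$ occurrences of a query pattern. It has *search cost* $Q$ if queries take $O(m+Q+occ)$ time.

Throughout, $k$ is a constant and $\varepsilon>0$ is an arbitrarily small constant. Words have $\Theta(\log n)$ bits.

### 1.1 Previous work

| Source | Alphabet | Space | Search cost |
|---|---|---|---|
| Cole, Gottlieb, Lewenstein [CGL] | any | $n\log^k n$ | $\log^k n\log\log n$ |
| Tsur [Ts] | any | $n(\alpha\log\alpha\log n)^k$ | $(\log_\alpha n)^k\log\log n$ |
| Chan et al. [C10] | constant | $n\log^{k-1}n$ | $\log^k n\log\log n$ |
| Chan et al. [C11] | constant | $n$ | $\log^{k(k+1)}n\log\log n$ |
| Kociumaka, Radoszewski [KR] | any | $n\log^{k-1}n$ | $\log^k n\log\log n$ |
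| [KR] | constant | $n\log^{k-2+\frac{2}{k+2-(k\bmod 2)}+\varepsilon}n$ | $\log^k n\log\log n$ |

Bibbens, Borevitz and McCauley [BBM] give up constant time per occurrence. For any alphabet they obtain linear space and query time $\tilde O(m+\log^{4k}n+occ\cdot\log^{2k}n)$.

The lower bounds of Cohen-Addad, Feuilloley and Starikovskaya [CFS] require $k=\Omega(\sqrt{\log n})$. Afshani and Nielsen [AN] proved a pointer-machine space bound of $\Omega(n(\log n/\log Q)^{k-1})$ for patterns with $k$ wildcards over large alphabets.

Kociumaka and Radoszewski ask whether the space can be reduced further and whether the query time can be reduced. They also point out the lack of lower bounds for constant $k$. This paper addresses all three points.

### 1.2 The lower-bound model

A *pointer index* for $T$ is a directed graph of out-degree at most two whose nodes are labelled with positions of $T$. Its size is its number of nodes. It has search cost $Q$ if, for some constant $\alpha$ independent of $T$, every pattern has a set $W$ of nodes such that:

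1. $|W|\le\alpha(Q+m+occ)$;
2. all of $W$ can be reached, inside $W$, from at most $\alpha(Q+m)$ start nodes;
3. for every occurrence $i$, some node of $W$ has its label in $[i,i+m)$.

Thus computation is free, the search may make $O(Q+m)$ random accesses, and the output is collected by following pointers. The pointer-machine model of Chazelle [Ch], used in [AN, CFS], is the special case with one start node and label exactly $i$. An errata tree with linked leaves is a pointer index.

### 1.3 Results

For real $\tau\ge0$ define

$$
\rho_k(\tau)=
\begin{cases}
1+\max\{v(k-v): v\in\mathbb Z,\ v>\tau\} & \text{if }\tau<k-1,\\[4pt]
\max\Big\{0,\ k+2-\min\limits_{r\in\mathbb Z,\ r\ge1}\big(r+\tfrac{\tau}{r}\big)\Big\} & \text{if }\tau\ge k-1.
\end{cases}
$$

**Theorem 1 (the exact trade-off).** Let $k\ge3$ and $\tau\ge0$.

- **(a)** Over any constant alphabet there is a pointer index with search cost $\log^{\tau+o(1)}n$ and size $O(n\log^{\rho_k(\tau)+\varepsilon}n)$.
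- **(b)** Over the binary alphabet there is no pointer index with search cost $\log^{\tau+o(1)}n$ and size $O(n\log^{\rho_k(\tau)-\varepsilon}n)$.

For example, $\rho_k(\tau)=0$ exactly when $\tau\ge\lfloor(k+2)^2/4\rfloor$. So a linear-size pointer index needs a search exponent quadratic in $k$, as in [C11].

The word RAM saves one more logarithm.

**Theorem 2 (word RAM).** Let $k\ge2$ and $\tau\ge0$. Over any constant alphabet there is an index with space $O(n+n\log^{\rho_k(\tau)-1+\varepsilon}n)$ and query time $O(m+\log^{\tau+o(1)}n+occ)$. For $\tau=0$ the query time is $O(m+occ)$.

Three cases are worth stating.

- Linear space suffices for search cost $\log^{\lfloor(k+1)^2/4\rfloor+\varepsilon}n$.
- Space $O(n\log^{\lfloor k^2/4\rfloor+\varepsilon}n)$ suffices for query time $O(m+occ)$.
- With $\tau$ slightly below $k$, the search cost is $o(\log^k n)$ and the space is $O(n\log^{k+1-2\sqrt k+\varepsilon}n)$.

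In the last case, the exact space exponents (omitting $\varepsilon$) compare as follows.

| $k$ | 2 | 3 | 4 | 6 | 9 | 16 |
|---|---|---|---|---|---|---|
| [KR] | 0.5 | 1.5 | 2.33 | 4.25 | 7.2 | 14.11 |
| Theorem 2 | 0 | 0.5 | 1 | 2 | 4 | 9 |

For large alphabets, pointer indexes admit no such improvement.

**Theorem 3 (errata trees are optimal).** Let $k\ge2$, and consider pointer indexes for texts over general alphabets.

- **(a)** None has search cost $\log^{O(1)}n$ and size $o(n(\log n/\log\log n)^k)$.
- **(b)** None has size $n\log^{O(1)}n$ and search cost $o((\log n/\log\log n)^k)$.

Finally, slower reporting lets us reduce the leading term of the space exponent.

**Theorem 4 (slower reporting).** Let $\tau\ge\max(k,9)$. Over any constant alphabet there is a word-RAM index with space $O(n+n\log^{k-2-\tau/3+\varepsilon}n)$ and query time
$$O\big(m+\log^{\tau+o(1)}n+occ\cdot\log^{2\tau/3+o(1)}n\big).$$
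It finds one occurrence, or decides that there is none, in time $O(m+\log^{\tau+o(1)}n)$.

For $\tau=k\ge9$ the space is $O(n\log^{2k/3-2+\varepsilon}n)$. In linear space and for $k\ge5$, the exponents $4k$ and $2k$ of [BBM] become $3k-6+\varepsilon$ and $2k-4+\varepsilon$ on constant alphabets. For $2\le k\le4$, Theorem 2 already improves both.

All our indexes have error-free queries and worst-case bounds. We do not optimize construction time. The lower bounds are for pointer indexes, and we claim no word-RAM lower bound. I could not consult two very recent manuscripts [C+, DGYZ], which may bear on the comparison for Theorem 4.

### 1.4 The main idea

Section 2 transforms any collection of strings so that each has only $O(\log n)$ nonzero symbols, while small Hamming distances are preserved. Every mismatch then lies in the support of the text string or in the support of the pattern. It can therefore be guessed for a factor $\log n$ in space *or* in time, whereas an errata tree pays in both.

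Now let $m=\log^c n$. Sampling text positions saves a factor $m$ in space. A search cost of $\log^\tau n$ lets the query guess $\tau/c$ mismatches by brute force, and each of these saves another factor $\log n$ in space. The total saving in the exponent is about $c+\tau/c\ge2\sqrt\tau$. Constant-weight codes show that no more is possible.

## 2. Making strings sparse

Identify the alphabet with $\mathbb Z_\sigma$. The *support* of a string is the set of its nonzero positions, and its *weight* is the size of its support.

**Lemma 5.** Let $X$ be a set of at most $2n$ strings of length $\mu$. There are a colouring of the positions $[0,\mu)$ with colours $0,\dots,k$ and length-preserving maps $\phi_0,\dots,\phi_k$ on strings of length at most $\mu$ such that, for each colour $b$:

1. If $y$ is a prefix of $y'$, then $\phi_b(y)$ is a prefix of $\phi_b(y')$.
2. Strings $y,y'$ of equal length agree on all positions of colour $b$ if and only if $\phi_b(y),\phi_b(y')$ do. In that case $\phi_b(y)-\phi_b(y')=y-y'$.
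3. For every $x\in X$, the weight of $\phi_b(x)$ is $O(\log n)$.

The proof runs the halving algorithm of online learning [Li] with randomly sampled feedback, as in label-efficient prediction [HP].

*Proof.* Colour the positions independently and uniformly. Fix $b$. Let $X_i(y)$ be the set of strings in $X$ that agree with $y$ on all positions of colour $b$ before $i$. Let $p_i(y)$ be the most frequent symbol at position $i$ in $X_i(y)$. Break ties in favour of the smallest symbol, and put $p_i(y)=0$ if $X_i(y)$ is empty. Define
$$\phi_b(y)[i]=y[i]-p_i(y).$$
Property 1 is immediate.

If $y$ and $y'$ agree on colour $b$, then $p_i(y)=p_i(y')$ for all $i$. This gives the identity in property 2. Otherwise, let $i$ be the first position of colour $b$ at which they differ. We still have $p_i(y)=p_i(y')$, so their images differ at $i$. This proves property 2.

For property 3, fix $x\in X$ and call $i$ a *mistake* if $x[i]\ne p_i(x)$. A mistake of colour $b$ gives $|X_{i+1}(x)|\le|X_i(x)|/2$. Since $x\in X_i(x)$ for all $i$, at most $\log_2(2n)$ mistakes have colour $b$.

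Whether $i$ is a mistake depends only on the colours of earlier positions. So each successive mistake has colour $b$ with probability $1/(k+1)$, conditionally on the past. The probability of at least $R$ mistakes is therefore at most
$$\Pr[\mathrm{Bin}(R,1/(k+1))\le\log_2(2n)].$$
By the Chernoff bound, this is at most $n^{-2}$ for a suitable $R=O(\log n)$. A union bound over $x$ and $b$ completes the proof. ∎

## 3. Anchors

The next lemma is due to Kociumaka and Radoszewski [KR], building on [KK, CKP+]. We include a proof with a simpler treatment of the periodic case, which also works for pointer indexes.

We use the *synchronizing sets* of Kempa and Kociumaka [KK, Proposition 8.10]. For every positive integer $\theta\le n/2$ there is a set $A_1\subseteq[0,n-2\theta]$ of size $O(n/\theta)$ with two properties:

- Whether $i\in A_1$ depends only on $T[i..i+2\theta)$.
- For $i\le n-3\theta+1$, the set $A_1$ misses $[i,i+\theta)$ if and only if $T[i..i+3\theta-1)$ has a period at most $\theta/3$.

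**Lemma 6.** Let $\gamma=3\theta-1\le n/(k+1)$. There are a set $A$ of $O(n/\gamma)$ text positions, called *anchors*, and a structure of size $O(n)$ with the following property.

Given $P$ with $m\ge(k+1)\gamma$, the structure computes a set $B\subseteq[0,m)$ of $O(1)$ *offsets* in $O(m)$ time. It also reports some occurrences by scanning initial segments of $O(1)$ linked lists. Every other occurrence $i$ satisfies $i+o\in A$ for some $o\in B$.

*Proof.* Call a string $F$ of length $\gamma$ *periodic* if its smallest period is at most $\theta/3$. If $F$ is a non-periodic substring of $T$, there is $\beta(F)<\theta$ such that $i+\beta(F)\in A_1$ for every exact copy $T[i..i+\gamma)$ of $F$.

Given a copy of a periodic $F$ inside a string, extend its smallest period in both directions. Call the positions where the string disagrees with this extension *deviations*. In $T$, call the maximal deviation-free interval around the copy a *run*. By the periodicity lemma, distinct runs overlap in fewer than $2\theta/3$ positions. Hence there are $O(n/\gamma)$ runs. Let $A$ consist of $A_1$ and the $k+1$ nearest deviations on each side of each run, or all of them if there are fewer.

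For each periodic substring $F$ and all $s,j\in[0,k]$, store a list of the positions $i\ge0$ such that a copy of $F$ starts at $i+s\gamma$. Let $\ell(i)$ be the largest $\ell\le n-i$ such that $T[i..i+\ell)$ has at most $j$ deviations for this copy. Sort the list by decreasing $\ell(i)$. The lists have total size $O(n)$. Attach the lists, periods and values $\beta(F)$ to the suffix tree of $T$.

For a query, consider each block $F=P[s\gamma..(s+1)\gamma)$, $0\le s\le k$, that is a substring of $T$.

- If $F$ is not periodic, add $s\gamma+\beta(F)$ to $B$.
- If $F$ is periodic, let $D_P$ be its set of deviations in $P$. Add the $k+1$ nearest on each side to $B$. If $|D_P|\le k$, report the positions with $\ell(i)\ge m$ in the list for $(F,s,k-|D_P|)$. These are occurrences by the triangle inequality.

Every occurrence $i$ matches some block exactly. If that block is not periodic, we are done. Otherwise let $D_T$ be its set of deviations in the string $T[i..i+m)$.

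If $D_P\cap D_T=\emptyset$, the Hamming distance equals $|D_P|+|D_T|$, so $i$ is reported. If not, choose a side of the block that contains a common deviation, and let $o$ be the nearest one on that side. Each deviation between the block and $o$ belongs to exactly one of the two sets, so it is a mismatch. Hence $o$ is among the $k+1$ nearest deviations in both strings. Thus $o\in B$ and $i+o\in A$. ∎

## 4. An index for one range of pattern lengths

Fix $\gamma$ as in Lemma 6, a length $\mu\le n$, and integers $0\le g,h\le k$. This section handles patterns with $(k+1)\gamma\le m\le\mu$ over a constant alphabet. We write $\Lambda$ for any factor bounded by $(\log\mu+\log\log n)^{O(1)}$, where the exponent depends only on $k$.

### 4.1 Sparse contexts

Pad $T$ on both sides with $\mu$ copies of a new symbol. This creates at most $2k$ extra occurrences, which we discard when we find them. For an anchor $a$ and an offset $o$, define the pairs of strings
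$$x_a=\big(T[a-1]\cdots T[a-\mu],\ T[a..a+\mu)\big),\qquad y_o=\big(P[o-1]\cdots P[0],\ P[o..m)\big).$$

Apply Lemma 5 to the set $X$ of all components of all $x_a$, and let $\phi_b$ act on pairs componentwise. Each component of $\phi_b(x_a)$ has weight at most $R$, for some $R=\Theta(\min(\mu,\log n))$.

Number the positions of a pair from $0$ in its left component and from $\mu$ in its right component. Position $\mu+i$ has the colour of position $i$. Then $y_o$ occupies the *window*
$$\Omega_o=[0,o)\cup[\mu,\mu+m-o).$$

**Packing.** We store a string of weight $O(R)$ as its sequence of *tokens*, in order of position and padded with zeros to a fixed length. A nonzero symbol $s$ at position $i$ has token $(\mu-i)\sigma+s$. This code takes $O(\log\mu)$ words, and a symbol can be changed in time $\Lambda$.

A string $p$ is a prefix of $z$ exactly when the code of $z$ starts with the tokens of $p$ and its next field is smaller than $(\mu-|p|+1)\sigma$. So the strings with a given prefix form an interval of codes.

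A trie on words, with a y-fast trie [Wi] at every node, supports predecessor search among keys of $\Lambda$ words. It uses space $\Lambda$ per key and time $\Lambda$ per search.

**Transforming the pattern.** Store the colouring and all $\phi_b(x_a)$. For each $b$, also store a compact trie of the restrictions of the strings in $X$ to colour $b$, with edge labels read from $T$. This takes space $O(n+(n/\gamma)\Lambda)$.

Given a component $y$ of $y_o$, the trie finds in $O(m)$ time some $x\in X$ that agrees with $y$ on colour $b$, if one exists. By Lemma 5,
$$\phi_b(y)=\phi_b(x)[0..|y|)+y-x[0..|y|).$$
We discard $(o,b)$ if either component has no such $x$, or if $\phi_b(y_o)$ has total weight above $2R+k$.

### 4.2 Items and probes

To *change* a position means to replace its symbol by a different one. When working with $\phi_b$, we never change a position of colour $b$. A dyadic interval has the form $[i2^j,(i+1)2^j)$; we use those of length at most $2\mu$.

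An **item** is formed as follows, in all possible ways.

1. Choose an anchor $a$ and a colour $b$.
2. Change a set $D$ of positions of $\phi_b(x_a)$, obtaining $(z^L,z^R)$. Either $|D|\le g$, or $D$ lies in the support of $\phi_b(x_a)$ and $|D|\le k-h$.
3. Choose a *tag* $(b,J_1,\dots,J_{|D|})$, where $J_i$ is a dyadic interval containing the $i$th smallest element of $D$.

A **probe** is formed as follows, in all possible ways.

1. Choose a pair $(o,b)$ that was not discarded.
2. Change a set $I$ of positions of $\phi_b(y_o)$, obtaining $(p^L,p^R)$. Either $|I|\le h$, or $I$ lies in the support of $\phi_b(y_o)$ and $|I|\le k-g$.
3. Take one fixed partition of $\Omega_o\setminus I$ into $O(\log\mu)$ dyadic intervals. Choose a tag $(b,J_1,\dots,J_j)$ with $0\le j\le k-|I|$ and each $J_i$ in the partition. Repetitions are allowed.

Put
$$U=(n/\gamma)\,(R^{k-h}+\mu^g),\qquad V=R^{k-g}+\mu^h .$$
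There are at most $U\Lambda$ items and $V\Lambda$ probes. The probes can be generated in time $O(m+V\Lambda)$.

An item and a probe *match* if their tags are equal, $p^L$ is a prefix of $z^L$, and $p^R$ is a prefix of $z^R$. The match *yields* the position $a-o$.

**Lemma 7.** Every match yields an occurrence in the padded text. Every occurrence not reported by Lemma 6 is yielded by a match. Each position is yielded by $O(1)$ matches.

*Proof.* In a match, equality of tags gives $D\subseteq\Omega_o\setminus I$ and $|D|+|I|\le k$. So, within the window, $\phi_b(x_a)$ and $\phi_b(y_o)$ differ exactly on $D\cup I$. This set avoids colour $b$. By Lemma 5, $x_a$ and $y_o$ also differ exactly on $D\cup I$ within the window. Hence $a-o$ is an occurrence.

Given the yielded position, there are $O(1)$ choices of $(o,b)$. They determine $a$ and $D\cup I$. There are at most $2^k$ ways to split this set into $D$ and $I$. The new symbols and the tag are then forced. This proves the last claim.

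Now let $i$ be an occurrence with $a=i+o\in A$ and $o\in B$. Let $M\subseteq\Omega_o$ be its set of mismatches. Since $|M|\le k$, some colour $b$ does not appear in $M$. By Lemma 5, $\xi=\phi_b(x_a)$ and $\pi=\phi_b(y_o)$ differ exactly on $M$ within the window. In particular, $(o,b)$ is not discarded, and $M\subseteq\operatorname{supp}\xi\cup\operatorname{supp}\pi$. Split $M$ as follows.

- If $|M\cap\operatorname{supp}\xi|\ge k-h$, let $D$ consist of $k-h$ of these positions. Then $I=M\setminus D$ has size at most $h$.
- Otherwise, if $|M\cap\operatorname{supp}\pi|\ge k-g$, let $I$ consist of $k-g$ of these positions. Then $D=M\setminus I$ has size at most $g$.
- Otherwise, let $D=M\cap\operatorname{supp}\xi$ and $I=M\setminus D\subseteq\operatorname{supp}\pi$.

In each case both sets are allowed. Change $\xi$ to agree with $\pi$ on $D$, and $\pi$ to agree with $\xi$ on $I$. For the tag, take the intervals of the partition that contain the elements of $D$. This gives a match. ∎

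### 4.3 Finding the matches

We use two known results.

- **Range reporting** [ABR]. For every constant $\delta>0$, a set of $N$ points in an $N\times N$ grid can be stored in space $O(N\log^\delta N)$ so that the $K$ points in a query rectangle are reported in time $O(\log\log N+K)$.
- **Function inversion** [BBM, Theorem 5], after Fiat and Naor [FN]. Let $f:[N]\to[N-1]\cup\{\bot\}$ be computable in time $E$, and suppose $|f^{-1}(y)|\le t$ for all $y\ne\bot$. Then a structure of size $O(N/t)$ lists $f^{-1}(y)$, for any $y\ne\bot$, in time $O(t^3E\log^{O(1)}(2t))$.

**Proposition 8.** For patterns with $(k+1)\gamma\le m\le\mu$ there are:

- **(a)** a pointer index of size $O(n+UR\Lambda)$ and search cost $V\Lambda$;
- **(b)** for every constant $\delta>0$, a word-RAM index with space $O(n+U\Lambda\log^\delta n)$ and search cost $V\Lambda$;
- **(c)** for $1\le t\le\log^{O(1)}n$, a word-RAM index with space $O\big(n+(n/\gamma)(1+R^{k+1}/t)\Lambda\big)$ and query time $O\big(m+(R^k+t^3+t^2\,occ)\Lambda\big)$. The term $t^2\,occ$ disappears if only one occurrence is wanted.

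*Proof.* By Lemmas 6 and 7, it suffices to list the $O(occ+1)$ matches. On the RAM, we remove duplicates with a bit array that is cleared after each query.

**(b)** Rank the items once by $(\text{tag},z^L)$ and once by $z^R$. Each item becomes a point. The items matching a probe form a rectangle, which predecessor search finds in time $\Lambda$. Apply range reporting.

**(a)** We turn the left prefix condition into an equality. Let the tokens of $z^L$ be at positions $i_1<\dots<i_s$, and put $i_{s+1}=\mu$. A *key* of $z^L$ consists of its first $j$ tokens, for some $0\le j\le s$, and a dyadic interval containing $i_{j+1}$. There are $O(R\log\mu)$ keys.

A key of $p^L$ consists of all its tokens and one interval from a fixed partition of $[|p^L|,\mu]$ into $O(\log\mu)$ dyadic intervals. The two strings share exactly one key if $p^L$ is a prefix of $z^L$, and no key otherwise.

For every item and each of its keys, create an *entry* $(\text{tag},\text{key},z^R)$, labelled with the anchor. Link all entries in sorted order. The matches of a probe form $O(\log\mu)$ intervals of this list, and we use one start node for each. The label $a$ lies inside the yielded occurrence $[a-o,a-o+m)$, as required.

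**(c)** Take $g=h=0$, and treat the entries with $|D|=j$ separately for each $j$. Such an entry is specified by an anchor, a colour, $j$ token indices, $j$ new symbols, the lengths of $j$ dyadic intervals, and the index of a key. It therefore has an integer *name* in a range of size $(n/\gamma)R^{j+1}\Lambda$. It can be computed from its name in time $\Lambda$.

Sort these entries, breaking ties by name, and cut them into blocks of size $t_j=\lceil t/R^{k-j}\rceil$. Store only the first entry of each block, in a predecessor structure. Let $f$ map a name to the number of its block, and an invalid name to $\bot$. This function is computable in time $\Lambda$. So function inversion recovers any block in time $t_j^3\Lambda$. The space used is
$$(n/\gamma)R^{j+1}\Lambda/t_j\le(n/\gamma)R^{k+1}\Lambda/t .$$

A probe whose tag has $j$ intervals has $|I|\le k-j$, so there are only $R^{k-j}\Lambda$ such probes. An interval of $K$ entries is recovered by decoding at most $K/t_j+2$ blocks. The total time for this $j$ is thus
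$$\big(R^{k-j}t_j^3+t_j^2(occ+1)\big)\Lambda\le(R^k+t^3+t^2\,occ)\Lambda .$$
Only the first and last decoded blocks of an interval can contain no match. So stopping at the first occurrence removes the last term. ∎

## 5. Proofs of the upper bounds

Write $\lambda=\log n$. Choose a constant $\eta>0$ with $(k+2)\eta\le1$, and also $(k+1)\eta\le\tau$ if $\tau>0$. Choose $\delta>0$ sufficiently small in terms of $k,\eta,\varepsilon$. Choose $C$ to be a sufficiently large multiple of $\delta$. We divide the pattern lengths into $O(1)$ ranges and build one index for each.

**Short patterns: $m\le\lambda^\eta$.** If $\tau>0$, search for all $O(m^k)$ strings within distance $k$ of $P$ in the suffix tree of $T$, with its leaves linked. The size is $O(n)$ and the search cost is $O(m^{k+1})=O(\lambda^\tau)$.

If $\tau=0$, store the answers to all short patterns that have an occurrence in a trie of linked lists. The query time is $O(m+occ)$. The size is $O(n\lambda^{(k+2)\eta})=O(n\lambda)$, which suffices because $\rho_k(0)\ge2$.

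**Long patterns: $m>\lambda^C$.** Apply Proposition 8(a) or (b) with $\mu=n$, $\gamma=\Theta(\lambda^C)$ and $g=h=0$. Here $\Lambda=\lambda^{O(1)}$, with an exponent independent of $C$. For large $C$, the size is $O(n)$ and the search cost is $O(m)$.

**All other patterns.** These are covered by the ranges $\lambda^{c-\delta}<m\le\lambda^c$, where $c\in[\eta,C]$ is a multiple of $\delta$. For such a range take $\mu=\lfloor\lambda^c\rfloor$ and $\gamma=\Theta(\lambda^{c-\delta})$. Then $\Lambda=\lambda^{o(1)}$, and $R=\Theta(\lambda^e)$ with $e=\min(c,1)$. Put
$$s_1=e(k-h)-c,\qquad s_2=c(g-1),\qquad s=\max(s_1,s_2),\qquad q=\max\big(e(k-g),\,ch\big).$$
Proposition 8 gives:

- search cost $\lambda^{q+o(1)}$;
- pointer size $O(n+n\lambda^{s+e+O(\delta)})$;
- RAM space $O(n+n\lambda^{s+O(\delta)})$.

**Proof of Theorems 1(a) and 2.** Write $\rho=\rho_k(\tau)$. It suffices to choose $g,h$ for each $c$ so that
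$$q\le\max(\tau,\,c-2\delta)\qquad\text{and}\qquad s\le\max\big(-c,\ \rho-1+O(\delta)\big).\tag{1}$$
The first inequality makes the search cost $O(m+\lambda^{\tau+o(1)})$, and $O(m)$ when $\tau=0$. The second gives both space bounds, because $e\le\min(c,1)$ and $c\ge\eta$ is much larger than $\delta$.

*Case $\tau\ge k-1$.* Take $h=\min(k,\lfloor\tau/c\rfloor)$. Take $g=0$ if $\tau\ge k$, and $g=1$ otherwise. Then $q\le\tau$.

If $h=k$, then $s_1=-c$. Otherwise $r=h+1$ satisfies $c>\tau/r$, so
$$s_1\le k+1-r-\tau/r\le\rho-1 .$$
If $g=0$, then $s_2=-c$. If $g=1$, then $s_2=0<\rho-1$, since $\rho\ge k+1-\tau>1$.

*Case $\tau<k-1$.* Take $h=0$ and $g=k+1-v$, where
$$v=\min\big(k+1,\ \lfloor\max(\tau,c-2\delta)\rfloor+1\big).$$
Then $q\le v-1\le\max(\tau,c-2\delta)$. Also $s_1=ek-c\le k-1\le\rho-1$, because the integer $k-1$ is admissible in the definition of $\rho$.

If $v=k+1$, then $s_2=-c$. Otherwise $\tau<v\le k$ and $c<v+2\delta$, so
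$$s_2=c(k-v)\le v(k-v)+2k\delta\le\rho-1+2k\delta .$$
This establishes (1) in both cases. ∎

**Proof of Theorem 4.** Short and long patterns are handled as above, in linear space.

For $c\le3$, use Proposition 8(b) with $g=0$ and $h=\min(k,\lfloor\tau/c\rfloor)$. Then $q\le\tau$ and $s_2=-c$. Either $s_1=-c$, or
$$s_1\le k+1-\tau/c-c\le k-2-\tau/3 .$$
The last step holds because $c+\tau/c$ decreases on $(0,3]$ when $\tau\ge9$.

For $c>3$, use Proposition 8(c) with $t=\lambda^{\tau/3}$. Since $\gamma=\Omega(\lambda^{3-\delta})$, the space is $O(n+n\lambda^{k-2-\tau/3+2\delta})$. Since $\tau\ge k$, the query time is as claimed. ∎

## 6. Proofs of the lower bounds

### 6.1 A counting lemma

The following adapts Chazelle's argument [Ch] to many start nodes.

**Lemma 9.** Let $T$ be a concatenation of strings called *records*. Let $\mathcal P$ be a family of length-$m$ patterns with $E$ occurrences in total. Suppose that:

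- every occurrence lies inside one record;
- each pattern occurs at most once in each record;
- for any two distinct records, at most $\Delta$ patterns occur in both.

If $Q+m=o(E/|\mathcal P|)$, then every pointer index with search cost $Q$ has size $\Omega(E/\Delta)$.

*Proof.* Let $S$ be the size of the index and $\alpha\ge1$ its constant. Call two nodes *close* if both can be reached from a common node in at most $16\alpha$ steps. Since the out-degree is at most two, there are $O(S)$ close pairs.

The patterns with at least $E/(2|\mathcal P|)$ occurrences account for at least $E/2$ occurrences. Take one such pattern, with $K$ occurrences. Its set $W$ has at most $2\alpha K$ nodes and is spanned by at most $K/4$ disjoint out-trees. Choose one witness node for each occurrence. The labels of these witnesses lie in distinct records.

List the witnesses of each tree in depth-first order. This gives at least $3K/4$ consecutive pairs. Their tree distances sum to at most $2|W|\le4\alpha K$. So at most $K/4$ of these distances exceed $16\alpha$, and at least $K/2$ of the pairs are close.

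Summing over the patterns gives at least $E/4$ close pairs, counted with multiplicity. A pair of nodes determines its two records, so it is counted at most $\Delta$ times. Hence $E/4=O(S\Delta)$. ∎

### 6.2 From dictionaries to texts

A *system* consists of two sets $X,Y\subseteq\Gamma^\ell$ such that every $x\in X$ and $y\in Y$ have Hamming distance at least $k$. Call $x$ and $y$ *adjacent* if their distance is exactly $k$. Write $\deg X$ and $\deg Y$ for the average degrees on the two sides. Let $\Delta$ bound the number of common neighbours of two distinct elements of $X$.

The next lemma embeds a system in a text. It gains a factor $d=\Theta(\log n/\log\log n)$ over plain concatenation, and this gain makes our bounds tight.

**Lemma 10.** Consider systems indexed by $d\to\infty$, with $d\le\ell\le d^{O(1)}$, $|\Gamma|\le d^{O(1)}$ and $|X|\le d^{O(d)}$. There are texts with $\log n=\Theta(d\log d)$ on which every pointer index with $Q+\ell=o(\deg Y)$ has size
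$$\Omega\Big(n\cdot\frac{d\,\deg X}{\ell\,\Delta}\Big).$$
The texts have an alphabet of size $d^{O(1)}$. If $\Gamma=\{0,1\}$ and $\ell\ge d\log d$, they can be made binary.

*Proof.* Each string has $d^{O(1)}$ strings within distance $2k$. So, for a prime $p$ with $2d<p\le d^{O(1)}$, greedy colouring gives a map $\kappa:X\to\mathbb F_p$ that separates any two distinct strings within distance $2k$.

Let $\#$ be a string of $k+1$ distinct new symbols. Take every $x\in X$ and every polynomial $f$ over $\mathbb F_p$ of degree at most $d$ whose degree-$d$ coefficient is $\kappa(x)$. Form the record
$$f(1)\cdots f(d)\ \#\ x\ f(d+1)\cdots f(2d).$$
Let $T$ be the concatenation of these records. Then $n=\Theta(|X|p^d\ell)$, so $\log n=\Theta(d\log d)$.

For every $y\in Y$, every $0\le j\le d$ and all $w_{j+1},\dots,w_{j+d}\in\mathbb F_p$, form the pattern
$$w_{j+1}\cdots w_d\ \#\ y\ w_{d+1}\cdots w_{d+j}.$$

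An occurrence must align its $\#$ with a copy of $\#$ in $T$, since otherwise all $k+1$ of these symbols mismatch. The string $y$ then causes at least $k$ mismatches. So the pattern occurs in the record $(x,f)$ exactly when $x$ is adjacent to $y$ and $f(i)=w_i$ for $j<i\le j+d$.

For each neighbour $x$ of $y$, interpolation gives exactly one such $f$. The patterns therefore have $\deg Y$ occurrences on average, and $(d+1)p^d|X|\deg X$ in total.

Suppose a pattern occurs in two distinct records $(x,f)$ and $(x',f')$. By the uniqueness just noted, $x\ne x'$. These two strings are within distance $2k$, so $\kappa(x)\ne\kappa(x')$. Thus $f-f'$ has degree exactly $d$, and its roots are precisely $j+1,\dots,j+d$. The two records therefore determine $j$ and all the $w_i$. They leave at most $\Delta$ choices for $y$. Lemma 9 now gives the bound.

In the binary case, first write each field element with $\lceil\log_2p\rceil=O(\log d)$ bits. Records and patterns still have length $\Theta(\ell)$, and the analysis is unchanged.

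There are now $k+3$ symbols. Encode the symbol $s$ as $110\,e_s\,0$, where $e_0=0^{k+2}$ and the other $e_s$ are the distinct unit vectors of length $k+2$. The substring $11$ appears only at the start of a codeword. A pattern not aligned with the codewords thus has a mismatch in each of its more than $k$ codewords. Distinct codewords have distance at least one, and those of $0$ and $1$ have distance exactly one. So the encoding preserves the occurrences. ∎

### 6.3 Binary alphabet: proof of Theorem 1(b)

We identify a set with its characteristic vector. Two sets whose sizes differ by $k$ have distance at least $k$, with equality exactly when one contains the other.

Both constructions use the power-sum codes of Graham and Sloane [GS], which rest on the following fact.

> **(∗)** Let $p>k$ be prime and $1\le u\le k$. If two disjoint nonempty subsets of $\mathbb F_p$ have the same size and the same power sums of degrees $1,\dots,u-1$, then that size is at least $u$.

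Otherwise Newton's identities would make the two sets the root sets of the same polynomial.

On the texts of Lemma 10 we have $\log n=d^{1+o(1)}$. The assumed search cost is therefore $Q\le d^{\tau+o(1)}$.

**Case $\tau\ge k-1$: reporting supersets.** If $\rho_k(\tau)=0$, note that a pattern of length one occurs everywhere. Every position must then be a label, and the size is at least $n$. So assume $\rho_k(\tau)>0$.

Let $r$ be the largest integer with $r(r-1)\le\tau$. This $r$ minimizes $r+\tau/r$. Since $\tau\ge2$, we have $r\ge2$ and $\tau/r\ge1$. Since $\rho_k(\tau)>0$, we have $r\le k$. Put $u=k+1-r$. Fix $c>\tau/r$, and take a prime $\ell=\Theta(d^c)$.

Partition the $d$-subsets of $\mathbb F_\ell$ by their first $u-1$ power sums, and let $X$ be a largest class. Let $Y$ consist of all $(d-k)$-subsets. Then
$$\deg X=\binom dk,\qquad \deg Y\ge\ell^{1-u}\,\frac{\binom{\ell}{d}\binom dk}{\binom{\ell}{d-k}}=\ell^{1-u}\binom{\ell-d+k}{k}=\Omega(\ell^r).$$
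As $cr>\tau$ and $r\ge2$, we have $Q+\ell=o(\deg Y)$.

For distinct $x,x'\in X$, apply (∗) to $x\setminus x'$ and $x'\setminus x$. This gives $|x\cap x'|\le d-u$. A common neighbour is a $(d-k)$-subset of $x\cap x'$, so we may take $\Delta=d^{k-u}$. By Lemma 10 the size is
$$\Omega(n\,d^{u+1}/\ell)=n\log^{k+2-r-c-o(1)}n .$$
Taking $c$ close to $\tau/r$ proves the claim.

**Case $\tau<k-1$: reporting subsets.** The maximum in the definition of $\rho_k(\tau)$ is attained at $v=\max(\lfloor\tau\rfloor+1,\lceil k/2\rceil)$. Since $k\ge3$, we have $2\le v\le k-1$. Put $u=k+1-v$, and fix $c$ with $1<c<v$.

Take a prime $p\in[2d,4d]$ and the ground set $\mathbb F_p\times[s]$, with $s$ chosen so that $\ell=ps=\Theta(d^c)$. Call a subset *rainbow* if its elements have distinct first coordinates. Partition the rainbow $(d-k)$-sets by the first $u-1$ power sums of their first coordinates, and let $X$ be a largest class. Let $Y$ consist of all rainbow $d$-sets.

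Every rainbow $(d-k)$-set has the same number of supersets in $Y$, and $X$ contains at least a $p^{1-u}$ fraction of these sets. Hence
$$\deg X=\binom{p-d+k}{k}s^k=\Omega(\ell^k),\qquad \deg Y\ge p^{1-u}\binom dk=\Omega(d^v).$$
As $v>\tau$ and $v>c$, we have $Q+\ell=o(\deg Y)$.

Suppose distinct $x,x'\in X$ lie in a common rainbow set. Then $x\setminus x'$ and $x'\setminus x$ have disjoint sets of first coordinates. By (∗), $|x\cup x'|\ge d-k+u$. So we may take $\Delta=\ell^{k-u}$. By Lemma 10 the size is
$$\Omega(n\,d\,\ell^{u-1})=n\log^{1+c(k-v)-o(1)}n .$$
Taking $c$ close to $v$ proves the claim. ∎

### 6.4 Large alphabets: proof of Theorem 3

We apply Lemma 10 with $\ell=d=\Theta(\log n/\log\log n)$. Let $C$ be a sufficiently large constant, and let $\star$ be an extra symbol.

**(a)** Take a prime $p=\Theta(d^C)$. Let $X$ consist of the strings $f(1)\cdots f(d)$, where $f$ ranges over the polynomials over $\mathbb F_p$ of degree at most $d-k$. Let $Y$ consist of the length-$d$ strings over $\mathbb F_p\cup\{\star\}$ with exactly $k$ stars.

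Then $\deg X=\binom dk$ and $\deg Y=p$. Two distinct polynomials agree in at most $d-k$ places, so $\Delta=1$. For any given polylogarithmic $Q$, a large $C$ ensures $Q+d=o(p)$. The size is therefore $\Omega(nd^k)$.

**(b)** Put $s=\lceil d^C\rceil$. Let $X$ consist of the length-$d$ strings over $[s]\cup\{\star\}$ with exactly $k$ stars, and let $Y=[s]^d$.

Then $\deg X=s^k$ and $\deg Y=\binom dk$. Two distinct strings of $X$ with a common neighbour have different sets of stars, so we may take $\Delta=s^{k-1}$. If $Q=o(d^k)$, then $Q+d=o(\deg Y)$, since $k\ge2$. The size is then $\Omega(nd^C)$. As $C$ is arbitrary, it is not $n\log^{O(1)}n$. ∎
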